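\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{Id}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{The critical Sobolev exponent for the Arnold conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a closed symplectically aspherical manifold, the Arnold conjecture is a theorem for Hamiltonian diffeomorphisms, but in dimension at least four it fails for their uniform limits. We locate the transition on the Sobolev scale. Consider the homeomorphisms which are uniform limits of Hamiltonian diffeomorphisms with derivatives bounded in $L^p$. In dimension $2n\geq 6$, we prove that they all satisfy the cup-length estimate if and only if $p\geq 2n$.

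For $p<2n$ the counterexamples exist on every closed connected symplectic manifold of dimension $2n\geq 6$. They have a single fixed point, are smooth away from it, are H\"older continuous, and belong to one-parameter groups.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. Arnold conjectured that a Hamiltonian diffeomorphism of $M$ cannot have fewer fixed points than the least number of critical points of a function on $M$. The homological form of the conjecture asks for at least $\cl(M)$ fixed points, where
\[
\cl(M):=1+\max\{k:\ u_1\cup\dots\cup u_k\neq 0\text{ for some }u_1,\dots,u_k\in H^{>0}(M)\}
\]
is the \emph{cup length} over a fixed field. Floer \cite{Floer} and Hofer \cite{Hofer} proved this estimate when $M$ is \emph{symplectically aspherical}, meaning that $\omega$ and $c_1$ vanish on $\pi_2(M)$; see also \cite{RO}. It is now known that some hypothesis on $M$ is needed. There are smooth counterexamples on the quadric threefold \cite{OpenAI} and on $S^2\times S^2$ \cite{Jiao}, and further examples with one or two fixed points \cite{OneTwo}.

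Some regularity is needed as well. Uniform limits of Hamiltonian diffeomorphisms of surfaces do obey the conjecture \cite{Matsumoto}. However, as soon as $2n\geq 4$, Buhovsky, Humili\`ere and Seyfaddini \cite{BHS1} constructed a Hamiltonian homeomorphism with just one fixed point, on aspherical manifolds as on all others. This leaves open the question of how much regularity the theorem of Floer and Hofer requires. To our knowledge, no counterexample on an aspherical manifold was known to be H\"older continuous or to have an integrable derivative.

The purpose of this article is to answer the question on the Sobolev scale. For $1\leq p<\infty$, let $\Ham^{1,p}(M,\omega)$ be the set of homeomorphisms of $M$ which are uniform limits of Hamiltonian diffeomorphisms $\phi_i$ satisfying
\[
\sup_i\int_M\|D\phi_i\|^p\,\omega^n<\infty .
\]
This set does not depend on the Riemannian metric used to measure $D\phi_i$, and it decreases as $p$ grows.

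\begin{theo}\label{theo:main}
Let $(M,\omega)$ be closed, connected and symplectically aspherical, of dimension $2n\geq 6$. Every element of $\Ham^{1,p}(M,\omega)$ has at least $\cl(M)$ fixed points if and only if $p\geq 2n$.
\end{theo}

Both implications grow out of the Arnold-type principle of \cite{BHS2,BHS3}. According to it, a Hamiltonian homeomorphism of an aspherical manifold with finitely many fixed points still has at least $\cl(M)$ distinct spectral invariants. The conjecture can therefore fail only when one fixed point is responsible for several action values. It was observed in \cite{BHS3} that this cannot occur for Hausdorff limits of Legendrians, because there the action is a coordinate of the intersection point. Our task is to decide for which $p$ it can occur.

\medskip
\noindent\textbf{Rigidity:} The positive half of Theorem \ref{theo:main} holds in all dimensions.

\begin{theo}\label{theo:rigid}
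Let $(M,\omega)$ be closed, connected and symplectically aspherical, of dimension $2n$. If $p\geq 2n$, every $\phi\in\Ham^{1,p}(M,\omega)$ has at least $\cl(M)$ fixed points.
\end{theo}

At the exponent $p=2n$, the Sobolev embedding gives no pointwise control of the action near a fixed point. It only gives control on many of the small spheres around that point. We perturb by a Hamiltonian whose derivative is supported on these spheres, and deduce from the energy-capacity inequality that no other action value can be a spectral invariant.

\medskip
\noindent\textbf{Flexibility:} The negative half needs no topological assumption.

\begin{theo}\label{theo:flexible}
Let $(M,\omega)$ be closed and connected, of dimension $2n\geq 6$, and let $1\leq p<2n$. There exist a point $o\in M$ and a continuous flow $(\phi^t)_{t\in\R}$ on $M$ such that, for $0<|t|\leq 1$:
\begin{enumerate}
\item $o$ is the only fixed point of $\phi^t$;
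\item $\phi^t$ is the limit, both uniformly and strongly in $W^{1,p}$, of a sequence of Hamiltonian diffeomorphisms, and in particular $\phi^t\in\Ham^{1,p}(M,\omega)$;
\item $\phi^t$ is H\"older continuous.
\end{enumerate}
On $M\setminus\{o\}$, the flow is generated by a smooth bounded autonomous Hamiltonian.
\end{theo}

As $\cl(M)\geq 2$, these two results imply Theorem \ref{theo:main}.

To prove Theorem \ref{theo:flexible}, we take a $C^2$ function whose critical set is an arc and contract the arc to a point. A contraction of this kind was used in \cite{BHS3} to produce a $C^0$ Lagrangian meeting the zero section of the cotangent bundle of a surface only once. The difficulty here is quantitative. At distance $r$ from $o$, the contraction and its inverse each have derivative of size about $r^{-1}$. Conjugating by them would in general cost $r^{-2}$, which only reaches $p<n$. We recover the missing power of $r$ by choosing an arc of dimension close to $3$ inside a Lagrangian plane.

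\begin{remark}
Two questions are not settled here. In dimension four Theorem \ref{theo:rigid} applies, but a Lagrangian plane has no room for our arc, and we do not know whether the exponent $4$ is optimal. Also, Theorem \ref{theo:rigid} uses the bound on the approximating sequence. We do not know whether every Hamiltonian homeomorphism with derivative in $L^p$ admits such a sequence.
\end{remark}

\subsection*{Organization of the paper}
Sections \ref{sec:symp} and \ref{sec:spec} fix the conventions and state the results we quote. Theorem \ref{theo:rigid} is proven in Section \ref{sec:rigid}. Theorem \ref{theo:flexible} is proven in Section \ref{sec:flexible}, which uses no Floer theory.

\subsection*{Acknowledgments}
Several ideas are borrowed. Following a spectral invariant along a perturbation whose effect on the spectrum is known is the method of \cite{BHS3}, where it is traced to Howard \cite{Howard}. Selecting good spheres is the classical Courant--Lebesgue argument. Functions which are not constant along an arc of critical points go back to Whitney \cite{Whitney}, and $C^1$ functions whose whole critical set is an arc are due to Pageault \cite{Pageault}. The fact that a map which straightens a snowflake gains smoothness is also exploited by Bonk and Heinonen \cite{BH}.

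\section{Preliminaries from symplectic geometry}\label{sec:symp}

\subsection{Hamiltonian flows}\label{sec:flows}
The vector field of a Hamiltonian $H$ is given by $\omega(X_H,\cdot)=-dH$, and its flow is written $\phi^t_H$. Hamiltonian diffeomorphisms are time-one maps of smooth, possibly time-dependent, Hamiltonians. Convergence in $W^{1,p}$ is understood after embedding the target $M$ in a Euclidean space.

We also use autonomous Hamiltonians $f$ of class $C^2$. The maps $\phi^t_f$ are then symplectic $C^1$ diffeomorphisms, and they depend continuously, in the $C^1$ topology, on $f\in C^2(M)$. By a theorem of Yorke \cite{Yorke}, the periods of the non-constant periodic orbits of a Lipschitz vector field on a Euclidean space have a positive lower bound. Extending $X_f$ to the ambient Euclidean space, we see that $\Fix(\phi^t_f)$ is the critical set of $f$ for all small $t\neq0$.

\subsection{Cotangent lifts}
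Points of $\R^{2n}$ are written $z=(q,\xi)$, and the symplectic form is $\sum d\xi_i\wedge dq_i$. We identify $\R^n$ with the Lagrangian plane $Q=\{\xi=0\}$. Matrices carry the operator norm, so that a symplectic matrix $S$ satisfies $\|S^{-1}\|=\|S\|\geq1$.

A diffeomorphism $u$ of $Q$ lifts to the symplectic diffeomorphism
\[
\widehat u(q,\xi)=(u(q),Du(q)^{-T}\xi).
\]
This lift commutes with the dilations of the variable $\xi$, and
\begin{equation}\label{eq:lift}
\|D\widehat u(q,\xi)\|\leq \|Du(q)\|+\|Du(q)^{-1}\|+\|Du(q)^{-1}\|^2\,\|D^2u(q)\|\,|\xi| .
\end{equation}

\section{Preliminaries on spectral invariants}\label{sec:spec}

In this section and the next, $M$ is symplectically aspherical. If the orbit of $x\in\Fix(\phi^1_H)$ bounds a disc $D$, its action is
\[
\mathcal A_H(x)=\int_0^1H_t(\phi^t_H(x))\,dt-\int_D\omega .
\]
For smooth $H$, these numbers form a compact nowhere dense set $\Spec(H)$. We write $H\#G$ for the concatenation which runs first the flow of $G$ and then that of $H$, each reparametrized in time. Its time-one map is $\phi^1_H\phi^1_G$. The displacement energy $e(U)$ of an open set $U$ is the infimum of $\int_0^1(\max F_t-\min F_t)\,dt$ over all $F$ such that $\phi^1_F(\overline U)\cap\overline U=\emptyset$.

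Floer homology assigns a number $c(a,H)$ to each smooth Hamiltonian $H$ and each non-zero $a\in H_*(M)$. We need the following standard properties; see \cite{Schwarz,FGS}.

\begin{prop}\label{prop:spec}
The numbers $c(a,H)$ are unchanged by reparametrizations of time and satisfy:
\begin{enumerate}
\item $c(a,H)\in\Spec(H)$;
\item $|c(a,H)-c(a,G)|\leq\int_0^1\max_M|H_t-G_t|\,dt$;
\item $c(a,H\#G)\leq c(a,H)+c([M],G)$;
\item $c([M],G)\leq 2e(U)$ if $G$ is supported in $U$.
\end{enumerate}
\end{prop}

We use the Arnold-type principle in the following form.

\begin{theo}[{\cite[Theorems 1.1 and 1.4]{BHS2}}]\label{theo:principle}
Suppose that $\phi^1_{H_i}$ converges uniformly to a homeomorphism $\phi$. Then $c(a,H_i)-c([M],H_i)$ converges for every non-zero $a\in H_*(M)$. If $\Fix(\phi)$ is finite, these limits take at least $\cl(M)$ distinct values.
\end{theo}

\section{Good spheres and proof of Theorem \ref{theo:rigid}}\label{sec:rigid}

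By H\"older's inequality it suffices to treat $p=2n$. Let $\phi_i=\phi^1_{H_i}$ converge uniformly to the homeomorphism $\phi$, with $D\phi_i$ bounded in $L^{2n}$. We may assume that $\Fix(\phi)=\{x_1,\dots,x_k\}$ is finite. The next proposition says that each of these points accounts for at most one spectral value.

\begin{prop}\label{prop:onevalue}
Let $\delta>0$. For every sufficiently large $i$ there are $k$ real numbers $A_1,\dots,A_k$, depending on $i$, such that each $c(a,H_i)$ is within $\delta$ of one of them.
\end{prop}

Let us first deduce the theorem. By Theorem \ref{theo:principle}, there are $\delta>0$ and $\cl(M)$ homology classes whose spectral invariants for $H_i$ are more than $2\delta$ apart for all large $i$. No two of them can be within $\delta$ of the same $A_j$. Hence $k\geq\cl(M)$.

\begin{proof}[Proof of Proposition \ref{prop:onevalue}]
Fix disjoint Darboux charts centered at the points $x_j$, and let $B_j(s)$ be the open ball of radius $s$ in the $j$th chart. Take $\rho>0$ small, and then $0<r<\rho/2$ such that $\phi(\overline{B_j(2r)})\subset B_j(\rho)$ for all $j$. For large $i$ we have
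\begin{equation}\label{eq:trap}
\phi_i(\overline{B_j(2r)})\subset B_j(\rho),\qquad \Fix(\phi_i)\subset\bigcup_jB_j(r).
\end{equation}
Fix such an $i$ and write $H=H_i$. The constants $C,C_1,C_2,C_3$ below do not depend on $\rho$, $r$ or $i$.

For $x\in B_j(2r)$, let $\ell_x$ be the loop formed by the trajectory $\phi^t_H(x)$ and the straight segment from $\phi_i(x)$ back to $x$. Its free homotopy class depends only on $j$. Call $j$ \emph{relevant} if this class is trivial, and in that case set
\[
S_j(x)=\int_0^1H_t(\phi^t_H(x))\,dt-\int_{D_x}\omega,
\]
where $D_x$ is a disc bounded by $\ell_x$. When $x$ moves, the area swept by the trajectory cancels the variation of the first term. Only the area swept by the segment remains, which gives
\[
dS_j(x)v=\tfrac12\,\omega\big(x-\phi_i(x),\,v+D\phi_i(x)v\big).
\]
Thus $|dS_j|\leq2\rho\|D\phi_i\|$, and so
\begin{equation}\label{eq:dS}
\|dS_j\|_{L^{2n}(B_j(2r))}\leq C\rho .
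\end{equation}

\begin{claim}\label{cl:spheres}
For each relevant $j$ there are $A_j\in\R$ and an open set $\mathcal G_j\subset(r,2r)$ of measure at least $r/2$, such that $|S_j(x)-A_j|\leq C_1\rho$ whenever $|x|\in\mathcal G_j$.
\end{claim}

\begin{proof}
The sphere $\{|x|=s\}$ has dimension $2n-1$. Morrey's inequality on it, after rescaling, reads
\[
\Big(\osc_{|x|=s}S_j\Big)^{2n}\leq Cs\int_{|x|=s}|dS_j|^{2n}.
\]
By \eqref{eq:dS}, the integral of the left side over $s\in(r,2r)$ is at most $Cr\rho^{2n}$. By Chebyshev's inequality, the oscillation is less than a fixed multiple of $\rho$ on an open set $\mathcal G_j$ of radii of measure at least $r/2$.

Let $\overline S(s)$ be the mean of $S_j$ on the sphere of radius $s$. H\"older's inequality gives
\[
\int_r^{2r}|\overline S{}'(s)|\,ds\leq Cr^{1-2n}\int_{B_j(2r)}|dS_j|\leq C\rho .
\]
We may therefore take $A_j=\overline S(r)$.
\end{proof}

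If $j$ is not relevant, put $\mathcal G_j=(r,2r)$ and $A_j=0$.

Let $U=\bigcup_jB_j(2r)$. Rescaling one fixed displacing Hamiltonian in each chart shows that $e(U)\leq Cr^2$ when $\rho$ is small. We can thus choose $\Lambda=C_2r^2$ with $\Lambda>2e(U)$. For each $j$, pick a smooth non-increasing function $g_j$, equal to $\Lambda$ on $[0,r]$ and to $0$ on $[2r,\infty)$, whose derivative has compact support in $\mathcal G_j$ and satisfies $|g_j'|\leq4\Lambda/r$. Let $G$ be the Hamiltonian equal to $g_j(|x|)$ on $B_j(2r)$ and to $0$ outside $U$.

\begin{claim}\label{cl:spectrum}
For all $\tau\in[0,1]$,
\[
\Spec(H\#\tau G)\subset\big(\Spec(H)+\tau\Lambda\big)\cup\bigcup_j\,[A_j-C_3\rho,\,A_j+C_3\rho].
\]
\end{claim}

\begin{proof}
Let $x$ be a fixed point of $\phi_i\phi^\tau_G$ with contractible orbit. If $dG(x)=0$, then $x$ is fixed by $\phi_i$. By \eqref{eq:trap} we have $G(x)=\Lambda$, so the action of $x$ is $\mathcal A_H(x)+\tau\Lambda$.

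Otherwise $x$ lies in some $B_j(2r)$ and $|x|\in\mathcal G_j$. The point $y=\phi^\tau_G(x)$ satisfies $|y|=|x|$ and $\phi_i(y)=x$. The orbit of $x$ differs from $\ell_y$ by a loop inside $B_j(2r)$, made of the $G$-trajectory from $x$ to $y$ and the segment from $y$ to $x$. In particular $j$ is relevant. This small loop has length at most $8\Lambda/r=8C_2r$, hence symplectic area at most $Cr^2$ in absolute value. The action of $x$ therefore differs from $S_j(y)$ by at most $\Lambda+Cr^2$, and Claim \ref{cl:spheres} applies to $y$.
\end{proof}

Suppose now that some $c(a,H)$ is at distance greater than $C_3\rho+\Lambda$ from every $A_j$. The function $c(\tau)=c(a,H\#\tau G)$ is continuous, and it stays within $\Lambda$ of $c(0)=c(a,H)$ for $\tau\in[0,1]$. By Claim \ref{cl:spectrum}, $c(\tau)-\tau\Lambda$ lies in the nowhere dense set $\Spec(H)$, so it is constant. The last two items of Proposition \ref{prop:spec} then give
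\[
\Lambda=c(1)-c(0)\leq c([M],G)\leq2e(U),
\]
contrary to the choice of $\Lambda$. Since $C_3\rho+\Lambda<\delta$ for small $\rho$, the proposition follows.
\end{proof}

\section{Contracting an arc and proof of Theorem \ref{theo:flexible}}\label{sec:flexible}

From now on $n\geq3$. Fix $p<p'<2n$ and $0<\eps<\frac1{10}$ such that $(1+5\eps)p'<2n$. The letter $C$ denotes constants which may change from line to line, but never depend on the points or on the indices $i,j,k$.

In Section \ref{sec:arc} we construct, depending on $n$ and $\eps$, a compact convex neighborhood $B$ of the origin in $\R^{2n}$ and an arc $K\subset Q$ in the interior of $B$. They satisfy the two lemmas below, which are proven in Sections \ref{sec:function} and \ref{sec:contraction}.

Let $B'$ be a Euclidean ball centered at the origin and containing $B$ in its interior. Multiplying $\omega$ by a large constant does not affect the theorem, so we regard $B'$ as a Darboux ball in $M$. Its center is the point $o$.

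\begin{lemma}\label{lem:function}
There is $f\in C^2(M)$, smooth outside $K$, whose flow $\varphi^t=\phi^t_f$ has the following properties for each $0<|t|\leq1$.
\begin{enumerate}
\item[(i)] $\Fix(\varphi^t)=K$ and $\varphi^t(B)\subset B'$.
\item[(ii)] There is a neighborhood $W\subset B$ of $K$ such that, if $z=(q,\xi)\in W$ and $\varphi^t(z)=(q',\xi')$, then
\[
\|D\varphi^t(z)-\id\|\leq C\,(|\xi|+|\xi'|)^{\frac12-\eps}.
\]
Here $W$ and $C$ may depend on $t$.
\end{enumerate}
\end{lemma}

For $r>0$, let $\Delta_r$ be the symplectic matrix $(q,\xi)\mapsto(rq,r^{-1}\xi)$.

\begin{lemma}\label{lem:contraction}
There are $\lambda,\mu,\nu\in(0,1)$ and symplectic diffeomorphisms $\Psi_k$, $k\geq0$, supported in $B$, with the following properties.
\begin{enumerate}
\item[(i)] $\Psi_{k+1}=\Psi_k$ outside $\lambda^kB$.
\item[(ii)] The set $N_k=\Psi_k(\lambda^kB)$ contains the $C^{-1}\mu^k$-neighborhood of $K$ and is contained in its $C\nu^k$-neighborhood.
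\item[(iii)] If $x\in B'$, $r=\max(|x|,\lambda^k)$ and $\Psi_k(x)=(q,\xi)$, then
\[
|\xi|\leq Cr^{2-\eps},\qquad\|\Delta_r\,D\Psi_k(x)\|\leq Cr^{-\eps}.
\]
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem \ref{theo:flexible} assuming the lemmas}

Extend $\Psi_k$ to $M$ by the identity and put $h_k=\Psi_k^{-1}$. For $l\geq k$, the maps $h_l$ and $h_k$ agree outside $N_k$, and both send $N_k$ onto $\lambda^kB$. Hence $h_k$ converges uniformly to a continuous map $h$ with $h^{-1}(\lambda^kB)=N_k$. Since $\bigcap N_k=K$, we have $h^{-1}(o)=K$, and $h$ restricts to a symplectic diffeomorphism $M\setminus K\to M\setminus\{o\}$.

The flow $\varphi^t$ preserves $K$, so it descends to a continuous flow $\phi^t$ defined by
\[
\phi^t\circ h=h\circ\varphi^t .
\]
On $M\setminus\{o\}$ this flow is generated by the smooth bounded function $f\circ h^{-1}$. For $0<|t|\leq1$ we have $\Fix(\phi^t)=\{o\}$ by Lemma \ref{lem:function}(i). This proves the first item of the theorem.

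Fix such a $t$, and write $\varphi=\varphi^t$, $\phi=\phi^t$ and $\phi_k=h_k\varphi h_k^{-1}$. The inequality
\[
d\big(\phi_k(h_kz),\phi(h_kz)\big)\leq d\big(h_k(\varphi z),h(\varphi z)\big)+d\big(\phi(hz),\phi(h_kz)\big)
\]
shows that $\phi_k\to\phi$ uniformly. Moreover, on any compact subset of $M\setminus\{o\}$ we have $\phi_k=\phi$ for large $k$. Set $\varrho(x)=|x|$ on $B'$ and $\varrho=1$ elsewhere.

\begin{claim}\label{cl:derivative}
For all $k$ and all $x\in M$,
\[
\|D\phi_k(x)\|\leq C\min\big(\varrho(x),\varrho(\phi_k(x))\big)^{-1-5\eps}.
\]
\end{claim}

\begin{proof}
Put $z=\Psi_k(x)$, $z'=\varphi(z)$ and $x'=h_k(z')=\phi_k(x)$. If neither $z$ nor $z'$ lies in $B$, then $\phi_k=\varphi$ near $x$ and the bound is clear. Otherwise all four points lie in $B'$. Let $r=\max(|x|,\lambda^k)$ and $r'=\max(|x'|,\lambda^k)$, and let $r_-\leq r_+$ be these two numbers in increasing order. They are bounded above. We have
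\[
D\phi_k(x)=\big(\Delta_{r'}D\Psi_k(x')\big)^{-1}\cdot\big(\Delta_{r'}D\varphi(z)\Delta_r^{-1}\big)\cdot\big(\Delta_rD\Psi_k(x)\big).
\]
The outer factors are symplectic matrices. By Lemma \ref{lem:contraction}(iii), each has norm at most $Cr_-^{-\eps}$. If $P_{11},\dots,P_{22}$ are the $n\times n$ blocks of $D\varphi(z)$, the middle factor is
\[
\begin{pmatrix}
(r'/r)\,P_{11}&rr'\,P_{12}\\[2pt]
(rr')^{-1}P_{21}&(r/r')\,P_{22}
\end{pmatrix}.
\]
All its blocks except the lower left one are bounded by $Cr_-^{-1}$. For that block we show that
\begin{equation}\label{eq:P21}
\|P_{21}\|\leq Cr_+^{1-3\eps}.
\end{equation}
If $z\in W$, Lemmas \ref{lem:function}(ii) and \ref{lem:contraction}(iii) give $\|P_{21}\|\leq Cr_+^{(2-\eps)(1/2-\eps)}$, which implies \eqref{eq:P21}. Suppose $z\notin W$, and fix $k_0$ with $N_{k_0}\subset W$. Then either $k<k_0$ or $x\notin\lambda^{k_0}B$. In both cases $r\geq C^{-1}$, and \eqref{eq:P21} holds again.

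The middle factor thus has norm at most $Cr_-^{-1-3\eps}$, and the claim follows.
\end{proof}

As $\phi_k$ preserves the volume, the claim yields
\[
\int_M\|D\phi_k\|^{p'}\omega^n\leq C\int_M\varrho^{-(1+5\eps)p'}\omega^n<\infty ,
\]
uniformly in $k$. Since $D\phi_k\to D\phi$ on $M\setminus\{o\}$ and $p<p'$, it follows that $\phi_k\to\phi$ in $W^{1,p}$. Now replace $f$, in the definition of $\phi_k$, by a smooth function sufficiently $C^2$-close to it. The result is a Hamiltonian diffeomorphism at $C^1$-distance less than $2^{-k}$ from $\phi_k$. This proves the second item.

It remains to check H\"older continuity. For $z\in N_k\setminus N_{k+1}$, the number $|h(z)|$ is comparable to $\lambda^k$, while $C^{-1}\mu^k\leq\dist(z,K)\leq C\nu^k$. The map $\varphi$ is bi-Lipschitz and fixes $K$, so it changes the distance to $K$ by a bounded factor. Hence there is $a\in(0,1)$ such that, near $o$,
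\[
C^{-1}|x|^{1/a}\leq|\phi(x)|\leq C|x|^a .
\]
By Claim \ref{cl:derivative}, it follows that $\|D\phi(x)\|\leq C|x|^{-\beta}$ for some $\beta\geq1$. Take $x,y$ near $o$ with $d=|x-y|\leq\frac14$, and put $s=d^{1/(2\beta)}$, so that $s\geq2d$. If $|x|\geq s$, integrating along the segment gives $|\phi(x)-\phi(y)|\leq Cs^{-\beta}d=Cd^{1/2}$. If $|x|<s$, then $|\phi(x)-\phi(y)|\leq|\phi(x)|+|\phi(y)|\leq Cs^a$. As $\phi$ is smooth away from $o$, this proves the third item.\qed

\subsection{Construction of the arc}\label{sec:arc}

Write $z=(q_1,y)$, where $y=(q_2,\dots,q_n,\xi)\in\R^{2n-1}$. The arc is obtained by folding a segment repeatedly. One fold stretches a tube of radius about $m^{-3}$ by a factor of about $m^2$ in every direction, and packs it into the unit tube.

\begin{lemma}\label{lem:fold}
There is $c_0\in(0,1)$ with the following property. For every large integer $m$, set $L=m^2$ and $b=3m^3/c_0$. Then there is a smooth time-dependent vector field $Y$ on $\R^{2n}$, periodic in $q_1$, supported in $\{|y|<1\}$ and tangent to $Q$, whose time-one map $\Gamma$ satisfies
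\[
\tfrac14L\,|v|\leq|D\Gamma(z)v|\leq4L\,|v|\qquad\text{whenever }|y|\leq1/b .
\]
\end{lemma}

\begin{proof}
In the plane, fix a smooth convex cap in $[0,1]\times[0,\infty)$ which joins $(0,0)$ to $(1,0)$ and is vertical near its ends. Let $\ell$ be its length. Consider the vertical segments $\{k\}\times[0,m-\ell]$, $k\in\Z$. Join consecutive segments alternately at the top, by a translate of the cap, and at the bottom, by a translate of its mirror image. We obtain a smooth embedded unit-speed curve $\gamma$ with $\gamma(s+2m)=\gamma(s)+(2,0)$.

The curvature of $\gamma$ is bounded above, and its normal injectivity radius is bounded below, independently of $m$. Let $\mathbf n$ be its positive unit normal. For some $c_0$ independent of $m$, the map
\[
\Sigma(s,u)=\gamma(s)+u\,\mathbf n(s)
\]
is then an orientation-preserving embedding of $\R\times[-c_0,c_0]$ into $\R\times(-2m,2m)$, and the singular values of $D\Sigma$ lie in $[\frac12,2]$.

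Let $\Sigma_2$ and $\Sigma_3$ denote $\Sigma$ acting on the coordinates $(q_1,q_2)$ and $(q_1,q_3)$ of $\R^{2n}$ respectively. This is where we use $n\geq3$. On the tube $\mathcal T=\{|y|\leq c_0m^{-2}\}$ define
\[
\Gamma'(z)=\Sigma_3\Sigma_2(m^2z).
\]
The singular values of $D\Gamma'$ lie in $[L/4,4L]$.

We can write $\Gamma'=\alpha_3\alpha_2\alpha_1$, where $\alpha_1(q_1,y)=(q_1,m^2y)$ and
\[
\alpha_2(q_1,q_2)=\begin{pmatrix}1/m&0\\0&1\end{pmatrix}\Sigma(m^2q_1,q_2),\qquad
\alpha_3(q_1,q_3)=\Sigma(mq_1,q_3),
\]
the remaining coordinates being unchanged. Each of the planar maps $\alpha_2,\alpha_3$ commutes with the translation $q_1\mapsto q_1+2$. It descends to an orientation-preserving embedding of the annulus $\R/2\Z\times[-c_0,c_0]$ into $\R/2\Z\times(-2m,2m)$ which is homotopic, hence isotopic, to the inclusion. Lift these isotopies to the strip, correcting them by a path of translations in $q_1$ if needed. Join $\alpha_1$ to the identity through dilations of $y$.

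Composing the three isotopies, we connect the inclusion of $\mathcal T$ to $\Gamma'$ through embeddings into $\{|y|<3m\}$. These embeddings commute with $q_1\mapsto q_1+2$ and with the involution $\xi\mapsto-\xi$. By isotopy extension in $\R/2\Z\times\R^{2n-1}$, the isotopy is induced by a periodic vector field supported in $\{|y|<3m\}$. Averaging this field over the involution makes it tangent to $Q$. Finally, we rescale by the factor $1/(3m)$.
\end{proof}

Put $\theta=16b/L^2=48/(c_0m)$. We fix $m$ so large that
\begin{equation}\label{eq:m}
\theta<\tfrac1{16},\qquad\theta\leq(4L)^{-\frac12+\eps},\qquad 4L<b .
\end{equation}
Let $T\geq1$ be a bound for $|Y|$. Define $I=[0,1]\times\{0\}$ and, for $j\geq0$,
\[
U_j=\{-4Tb^{-j}\leq q_1\leq1+4Tb^{-j},\ |y|\leq b^{-j}\},\qquad D_j=U_j\cap Q .
\]
The convex set announced at the start of Section \ref{sec:flexible} is $B=D_0\times\{|\xi|\leq1\}$. It contains $U_0$.

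Let $Y_j=\chi_j(q_1)Y$, where $\chi_j\colon\R\to[0,1]$ equals $1$ on $[-2T,b^j+2T]$, is supported in $[-3T,b^j+3T]$, and has derivatives bounded uniformly in $j$. Let $\Gamma_j$ be the time-one map of the rescaled field $b^{-j}Y_j(b^jz)$. It is supported in the interior of $U_j$, it preserves $Q$, and on $U_{j+1}$ it coincides with $z\mapsto b^{-j}\Gamma(b^jz)$. Consequently
\begin{gather}
|\Gamma_j^{\pm1}-\id|\leq Cb^{-j},\qquad\|D\Gamma_j^{\pm1}\|\leq C,\qquad\|D^2\Gamma_j^{\pm1}\|\leq Cb^j,\label{eq:Gj}\\
\tfrac14L\,|v|\leq|D\Gamma_j\,v|\leq4L\,|v|\quad\text{on }U_{j+1}.\label{eq:Gjgood}
\end{gather}
We now set
\[
\sigma_j=\Gamma_0\circ\dots\circ\Gamma_{j-1},\qquad\kappa_j=\sigma_j^{-1},\qquad W_j=\sigma_j(U_j),\qquad K=\bigcap_jW_j .
\]
Since $\Gamma_j(U_{j+1})\subset U_j$, the sets $W_j$ decrease, and \eqref{eq:Gjgood} gives
\begin{equation}\label{eq:sigma}
(L/4)^j|v|\leq|D\sigma_j\,v|\leq(4L)^j|v|\quad\text{on }U_j .
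\end{equation}

\begin{lemma}\label{lem:arc}
The maps $\kappa_j$ converge in the $C^2$ topology to a homeomorphism $\kappa$ which preserves $Q$ and is supported in $B$. It satisfies $\kappa(W_j)=U_j$ and $\kappa(K)=I$. In particular $K$ is an arc in $Q$. Moreover:
\begin{enumerate}
\item[(i)] $D\kappa$ and $D^2\kappa$ vanish on $K$. Outside $K$, the map $\kappa$ is a smooth diffeomorphism, and on $W_j\setminus W_{j+1}$,
\[
C^{-1}(4L)^{-j}|v|\leq|D\kappa\,v|\leq C(4/L)^j|v|,\qquad\|D^2\kappa\|\leq C\theta^j .
\]
\item[(ii)] The distance from $W_{j+1}$ to the complement of $W_j$ is at least $C^{-1}(L/(4b))^j$.
\item[(iii)] $W_j$ lies in the $C(4L/b)^j$-neighborhood of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\kappa_{j+1}=\Gamma_j^{-1}\kappa_j$, and this map equals $\kappa_j$ outside $W_j$. By \eqref{eq:sigma}, $\|D\kappa_j\|\leq(4/L)^j$ on $W_j$. Let $\beta_j=\sup_{W_j}\|D^2\kappa_j\|$. The chain rule, together with \eqref{eq:Gj} and \eqref{eq:Gjgood}, gives
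\[
\beta_{j+1}\leq Cb^j(4/L)^{2j}+(4/L)\beta_j\leq C\theta^j+\tfrac\theta2\beta_j .
\]
Hence $\beta_j\leq C\theta^j$. Using only \eqref{eq:Gj} for the last factor, we see that the inequalities in (i) hold for $\kappa_{j+1}$ on all of $W_j$. It follows that $\|\kappa_{j+1}-\kappa_j\|_{C^2}\leq C\theta^j$, so the sequence converges in $C^2$. The limit $\kappa$ agrees with $\kappa_{j+1}$ outside $W_{j+1}$, and (i) follows.

Since $U_j$ is convex, \eqref{eq:Gj} and \eqref{eq:sigma} give $|\sigma_{j+1}-\sigma_j|\leq C(4L/b)^j$. Thus $\sigma_j$ converges uniformly to a map $\sigma$, which is inverse to $\kappa$. For $l\geq j$ the map $\Gamma_l$ is supported in $U_j$, so $\kappa(W_j)=U_j$ and $\kappa(K)=I$.

A path in $W_j$ from $W_{j+1}$ to $\partial W_j$ is sent by $\kappa$ to a path of length at least $b^{-j}/2$. As $\|D\kappa\|\leq C(4/L)^j$ on $W_j$, we obtain (ii).

Finally, every $z\in U_j$ is within $Cb^{-j}$ of some $z_0\in I$. Both $|\sigma_j(z)-\sigma_j(z_0)|$ and $|\sigma_j(z_0)-\sigma(z_0)|$ are at most $C(4L/b)^j$. This gives (iii).
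\end{proof}

\subsection{Proof of Lemma \ref{lem:function}}\label{sec:function}

We begin with a function adapted to the straight segment $I$.

\begin{claim}\label{cl:f0}
There are a finite set $P\subset I$ and a continuous function $f_0$ on $M$, smooth and without critical points on $M\setminus P$, such that on $B\setminus P$
\[
|df_0|\leq C,\qquad\|D^2f_0\|\leq C/\dist(\cdot,P),
\]
and such that $|\partial_qf_0|\geq C^{-1}$ at all points of $Q\setminus P$ sufficiently close to $I$.
\end{claim}

\begin{proof}
Take a Morse function $F$ on $M$. As $M$ is connected, we can compose $F$ with a diffeomorphism so that its critical set $P$ consists of interior points of $I$, and so that near each $z_0\in P$
\[
F(z_0+v)=F(z_0)+\textstyle\sum\pm v_i^2
\]
in our coordinates. In particular $\partial_qF\neq0$ on $Q\setminus P$ near $P$.

Let $\chi$ be a cut-off function on $B'$ which vanishes near $P$ and equals $1$ near the part of $I$ outside these quadratic charts. Add $\chi\langle w,q\rangle$ to $F$, where $w$ is small and $-w$ is not on the curve $\partial_qF(I)\subset\R^n$. This creates no critical point and ensures that $\partial_qF\neq0$ on $I\setminus P$.

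Let $\pi$ be a homeomorphism which is supported in small balls centered at the points of $P$, is radial in each of them, is a diffeomorphism off $P$, and satisfies $\pi(z_0+v)=z_0+|v|^{-1/2}v$ for small $v$. It preserves $Q$ and $I$. Put $f_0=F\circ\pi$. Near $z_0$, the function $f_0-f_0(z_0)$ is homogeneous of degree one in $v$, and its restriction to $Q\setminus\{z_0\}$ has no critical point. The estimates follow by homogeneity near $P$ and by compactness elsewhere.
\end{proof}

Extend $\kappa$ to $M$ by the identity and set $f=f_0\circ\kappa$. Outside $K$, this function is smooth and has no critical point. The map $\kappa$ sends $W_j\setminus W_{j+1}$ to $U_j\setminus U_{j+1}$, where $\|D^2f_0\|\leq Cb^j$. Since $b^j(4/L)^{2j}=\theta^j$, Lemma \ref{lem:arc}(i) gives
\begin{equation}\label{eq:upper}
|df|\leq C(4/L)^j,\qquad\|D^2f\|\leq C\theta^j\qquad\text{on }W_j\setminus W_{j+1}.
\end{equation}
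Because $\kappa$ preserves $Q$, we also have, for large $j$,
\begin{equation}\label{eq:lower}
|\partial_qf|\geq C^{-1}(4L)^{-j}\qquad\text{on }Q\cap(W_j\setminus W_{j+1}).
\end{equation}
Outside the finite set $\kappa^{-1}(P)$, the function $f$ is $C^2$, and its first two derivatives vanish along $K$. By \eqref{eq:upper}, these derivatives tend to zero at the points of $\kappa^{-1}(P)$. Therefore $f\in C^2(M)$, its critical set is $K$, and $D^2f=0$ on $K$. After multiplying $f$ by a small positive constant, property (i) holds by Section \ref{sec:flows}.

We turn to (ii). On $K$ we have $D\varphi^t=\id$. It therefore suffices to consider $z=(q,\xi)\in W_j\setminus W_{j+1}$ with $j$ large. By Lemma \ref{lem:arc}(ii), a ball $\mathcal B$ centered at $z$ of radius $C^{-1}(L/(4b))^j$ lies in $W_{j-1}\setminus W_{j+2}$. After enlarging $C$, \eqref{eq:upper} holds on $\mathcal B$ and \eqref{eq:lower} holds on $\mathcal B\cap Q$.

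Since $(4/L)^j=\theta^j(L/(4b))^j$, the speed of the flow in $\mathcal B$ is much smaller than the radius of $\mathcal B$. Thus, for $|s|\leq1$, the point $\varphi^s(z)$ stays in $\mathcal B$ and within $C(4/L)^j$ of $z$. Gronwall's inequality and \eqref{eq:m} give
\[
\|D\varphi^t(z)-\id\|\leq C\theta^j\leq C\big((4L)^{-j}\big)^{\frac12-\eps}.
\]
It remains to prove that $|\xi|+|\xi'|\geq C^{-1}(4L)^{-j}$. We may assume $|\xi|\leq(4L)^{-j}$. Then $(q,0)\in\mathcal B$, and the whole trajectory is within $C(4/L)^j$ of $(q,0)$. From the equation $\dot\xi=-\partial_qf$ and \eqref{eq:upper} we get
\[
|\xi'-\xi+t\,\partial_qf(q,0)|\leq C|t|\,\theta^j(4/L)^j=C|t|\,(16\theta)^j(4L)^{-j}.
\]
As $16\theta<1$, \eqref{eq:lower} implies that $|\xi'-\xi|\geq C^{-1}|t|(4L)^{-j}$ for large $j$.\qed

\subsection{Proof of Lemma \ref{lem:contraction}}\label{sec:contraction}

The map $\Psi_k$ is a composition of two maps. The first spreads $\lambda^kB$ along the segment $I$, and the second folds $I$ towards $K$. Below, $\widehat\Gamma_j$ and $\widehat\sigma_j$ denote the cotangent lifts of the restrictions of $\Gamma_j$ and $\sigma_j$ to $Q$. The small number $\lambda$ is chosen at the end, and the constants $C$ may depend on it.

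\medskip
\noindent\textbf{Spreading along the segment:} Choose an increasing diffeomorphism $\zeta_1$ of $\R$ with $\zeta_1(s)=s/b$ for $s\leq0$ and $\zeta_1(s)=1+(s-1)/b$ for $s\geq1$. Put
\[
\zeta(q)=(\zeta_1(q_1),q_2/b,\dots,q_n/b),
\]
so that $\zeta(D_j)=D_{j+1}$. Let $A_0>1$ bound $\|D\zeta\|$ and $\|D\zeta^{-1}\|$, and assume $\lambda\leq A_0^{-2}$. Define
\[
R_j(q,\xi)=(q,\lambda^{2j}\xi),\qquad E=R_1\circ\widehat\zeta .
\]

For $s\in[0,1]$, the map $u_s=(1-s)\lambda\,\id+s\zeta$ is a diffeomorphism of $Q$, whose derivative is diagonal with entries at least $\lambda$. By convexity it sends $D_0$ into the interior of $D_0$. Hence $E_s=R_1\circ\widehat{u_s}$ sends $B$ into the interior of $B$. We have $E_0=\lambda\,\id$ and $E_1=E$, and the maps $x\mapsto E_s(x/\lambda)$ form a Hamiltonian isotopy of $\R^{2n}$. Cutting off its Hamiltonian, we obtain a symplectic diffeomorphism $g$, supported in the interior of $B$, such that $g(\lambda x)=E(x)$ for $x\in B$.

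Set $g_j(x)=\lambda^jg(\lambda^{-j}x)$ and $\Theta_k=g_0\circ\dots\circ g_{k-1}$. Then $\Theta_{k+1}=\Theta_k$ outside $\lambda^kB$, and by induction
\begin{equation}\label{eq:Theta}
\Theta_j(\lambda^jx)=E^j(x),\qquad\Theta_{j+1}(\lambda^jx)=E^j(g(x))\qquad\text{for }x\in B .
\end{equation}
Note that $E^j=R_j\circ\widehat{\zeta^j}$. Put $\eta=\lambda^2/A_0$ and $V_j=D_j\times\{|\xi|\leq\eta^j\}$. Then $V_0=B$ and
\begin{equation}\label{eq:boxes}
V_j\subset E^j(B)\subset D_j\times\{|\xi|\leq(A_0\lambda^2)^j\},\qquad E^{2j}(B)\subset V_j .
\end{equation}
The last inclusion holds because $(A_0\lambda^2)^2\leq\eta$.

\medskip
\noindent\textbf{Folding:} Let $\chi$ be a cut-off function equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. Let $\overline F_j$ be the time-one map of the Hamiltonian $\chi(|\xi|)\langle\xi,Y_j(q,0)\rangle$. Its derivative is bounded uniformly in $j$. Moreover, there is $\eta_0>0$, independent of $j$ and $\lambda$, such that on $\{|\xi|\leq\eta_0\}$ the map $\overline F_j$ is the cotangent lift of the time-one map of $Y_j|_Q$. We assume $\eta\leq\eta_0$ and set
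\[
Z_j(q,\xi)=(b^{-j}q,\eta^j\xi),\qquad F_j=Z_j\overline F_jZ_j^{-1},\qquad\Phi_k=F_0\circ\dots\circ F_{k-1}.
\]
The map $F_j$ is symplectic, is supported in $V_j$, and equals $\widehat\Gamma_j$ on $\{|\xi|\leq\eta^{j+1}\}$. By induction,
\begin{equation}\label{eq:Phi}
\Phi_k=\widehat\sigma_k\quad\text{on }V_k .
\end{equation}
We define $\Psi_k=\Phi_k\circ\Theta_k$ and verify the three properties.

\medskip
\noindent\textbf{Property (i):} If $x\notin\lambda^kB$, then $\Theta_{k+1}(x)=\Theta_k(x)$. This point lies outside $E^k(B)$, hence outside $V_k$, so it is fixed by $F_k$.

\medskip
\noindent\textbf{Property (ii):} We have $N_k=\Phi_k(E^k(B))$. Since $F_l$ preserves $V_k$ for $l\geq k$, \eqref{eq:boxes} and \eqref{eq:Phi} give
\[
N_{2k}\subset\widehat\sigma_k(V_k)\subset N_k .
\]
The set in the middle lies over $W_k\cap Q$. By \eqref{eq:sigma}, each of its fibers contains the ball $\{|\xi|\leq(\eta/(4L))^k\}$ and is contained in $\{|\xi|\leq\eta^k\}$. As the sets $N_k$ decrease, (ii) follows from items (ii) and (iii) of Lemma \ref{lem:arc}.

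\medskip
\noindent\textbf{Property (iii):} If $x\notin B$ or $k=0$, then $\Psi_k$ is the identity near $x$ and $r$ is comparable to $1$, so the estimates are clear. Otherwise, let $j\leq k$ be the largest index with $x\in\lambda^jB$. Then $r$ is comparable to $\lambda^j$. By (i), in estimating $\Psi_k$ near $x$ we may assume $k\in\{j,j+1\}$.

Call a quantity \emph{moderate} if it is bounded by $CA^j$, where $A$ does not depend on $\lambda$. Consider the map
\[
\Xi(x_0)=R_j^{-1}\Psi_k(\lambda^jx_0),\qquad x_0\in B .
\]

\begin{claim}\label{cl:moderate}
The $\xi$-component of $\Xi$ and the derivative $D\Xi$ are moderate on $B$.
\end{claim}

\begin{proof}
By \eqref{eq:Gj} and the chain rule, the first two derivatives of $\zeta^{\pm j}$, and of $\sigma_i^{\pm1}$ and $\Gamma_i^{\pm1}$ for $i\leq j$, are moderate. By \eqref{eq:lift}, the lifts of these maps therefore have the following property:
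\begin{quote}
$(*)$ at a point with moderate $\xi$-component, the derivative is moderate and the image has moderate $\xi$-component.
\end{quote}

Let $w=E^j(g^{k-j}(x_0))$, a point of $V_0$, and let $i\leq k-1$ be the largest index with $w\in V_i$. Note that $i\leq j$. Near $w$ we have $\Phi_k=\Phi_iF_i$, and $F_i(w)\in V_i$. Since $R_j$ commutes with lifts, \eqref{eq:Theta} and \eqref{eq:Phi} show that $\Xi$ has the same value and the same derivative at $x_0$ as
\[
\widehat\sigma_i\circ(R_j^{-1}F_iR_j)\circ\widehat{\zeta^j}\circ g^{k-j}.
\]
The map $g^{k-j}$ preserves $B$ and has derivative bounded by $C$. So it remains to check $(*)$ for $R_j^{-1}F_iR_j$ at the point $R_j^{-1}w$. Let $\xi_w$ be the $\xi$-component of $w$.

If $|\xi_w|<\eta^{i+1}$, then $R_j^{-1}F_iR_j=\widehat\Gamma_i$ near this point, and we are done. Otherwise \eqref{eq:boxes} gives $\eta^{i+1}\leq(A_0\lambda^2)^j$. On the other hand $\eta^i\geq\eta^j=A_0^{-j}\lambda^{2j}$. Hence
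\[
A_0^{-j}\leq\eta^i\lambda^{-2j}\leq\eta^{-1}A_0^j .
\]
It follows that the diagonal matrix $R_j^{-1}Z_i$ and its inverse are moderate. The map $R_j^{-1}F_iR_j$ is the conjugate of $\overline F_i$ by this matrix, so its derivative is moderate. Since $F_i(w)\in V_i$, the $\xi$-component of the image has norm at most $\eta^i\lambda^{-2j}$, which is moderate too.
\end{proof}

We have $D\Xi(\lambda^{-j}x)=\Delta_{\lambda^j}D\Psi_k(x)$. Writing $\Psi_k(x)=(q,\xi)$, the claim therefore says that
\[
|\xi|\leq CA^j\lambda^{2j},\qquad\|\Delta_{\lambda^j}D\Psi_k(x)\|\leq CA^j .
\]
As $A$ does not depend on $\lambda$, we can choose $\lambda$ so small that $A\leq\lambda^{-\eps}$. Since $r$ is comparable to $\lambda^j$, this gives (iii). The proof of Lemma \ref{lem:contraction}, and with it that of Theorem \ref{theo:flexible}, is complete.\qed

\end{document}
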